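\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\zh}{\widehat{\ZZ}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
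\DeclareMathOperator{\Vol}{Vol}

\title{Open Adelic Galois Images for Hypersurfaces of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $n\ge2$ and let $d$ be large. We prove that for a positive proportion of the hypersurfaces of dimension $n$ and degree $d$ over $\QQ$, the adelic Galois image on primitive cohomology is open in that of the universal family. For $n$ odd and $d$ even, the image is all of $\GSp_N(\zh)$. These hypersurfaces satisfy Larsen's maximality conjecture, and their powers satisfy the Tate conjecture over $\QQ$ at every prime. A Zariski dense set of them satisfies the Mumford--Tate conjecture at every prime. The isogeny theorems used for abelian varieties are replaced by finitely many toric degenerations, which we find using the distribution of the divisors of a typical integer.
\end{abstract}

\maketitle

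\section{Introduction and Statement of Results}

\subsection{Background}
Serre proved that the adelic Galois image of a non-CM elliptic curve is open \cite{Se72}, and he later conjectured an analogue for all motives \cite[11.4, 11.8]{Se94}. Larsen isolated a version that does not involve Hodge theory. It asserts that for all large $\ell$, the $\ell$-adic image pulls back to a hyperspecial maximal compact subgroup of the simply connected group attached to its Zariski closure. He proved this for a set of primes $\ell$ of density $1$ \cite{La95}. Hui and Larsen reached all large $\ell$ for groups of type $A$ \cite{HL16}, and for abelian varieties and the second cohomology of hyperk\"ahler varieties \cite{HL20}.

In \cite[\S1.1]{HL20} they single out the obstacle to going further: a Zariski dense subgroup of $\Sp_N(\ZZ_\ell)$ might reduce modulo $\ell$ to $\Sp_a\times\Sp_{N-a}$. For abelian varieties, Faltings' theorem rules this out for large $\ell$. For hypersurfaces of large degree no such theorem is available, and even the following existence question has been open.

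\begin{question}
Is there a smooth hypersurface over $\QQ$, of given dimension and degree, whose adelic Galois image has finite index in that of the universal family?
\end{question}

For finitely many primes at a time, Hilbert's Irreducibility Theorem gives a positive answer; see \cite{Te85} and \cite[\S10.6]{Se97}. Baldi, Binyamini, and Urbanik recently showed that, for a fixed $\ell$, most integral members of a Lefschetz pencil also satisfy the $\ell$-adic Mumford--Tate conjecture \cite{BBU}. These results do not produce one hypersurface that works for all $\ell$. Statements covering all primes at once are known for abelian schemes \cite{Ca15}, with density $1$ over rational bases \cite{LSTX,Zy}, for Shimura varieties of abelian type \cite{CM}, and in positive characteristic \cite{BGP}. The results in characteristic $0$ all rest on isogeny theorems for abelian varieties.

\subsection{Main Result}
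Let $\Lambda$ be the lattice of integral forms of degree $d\geq3$ in $x_0,\dots,x_{n+1}$. By a \emph{congruence class} we mean a set $F_0+M\Lambda$ with $M\ge1$. If $F\in\Lambda$ defines a smooth hypersurface $X_F$, then $G_\QQ$ acts on
\[
H^n(X_{F,\ol\QQ},\zh(\lceil n/2\rceil))_{\mathrm{prim}},\qquad\text{which has rank}\quad N=\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}.
\]
The image $H_F$ lies in $\GSp_N(\zh)$ if $n$ is odd, and in an orthogonal group if $n$ is even. It is contained in the monodromy group $\Pi$ of the universal smooth hypersurface over $\QQ$. Commutator subgroups of profinite groups are always taken to be closed.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a $d_0(n)$ such that the following holds for all $d\ge d_0(n)$. Every congruence class in $\Lambda$ contains a congruence class $\mathcal C$ such that, for every $F\in\mathcal C$, the hypersurface $X_F$ is smooth and
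\[
[H_F,H_F]=[\Pi,\Pi].
\]
Moreover, for every $F\in\mathcal C$:
\begin{enumerate}
\item if $n$ is odd, then $H_F$ is open in $\GSp_N(\zh)$, with equality when $d$ is even;
\item if $n$ is even, then $[\Pi:H_F]\le2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The forms satisfying the conclusion therefore have positive lower density, and they contain a dense open subset of $\Lambda$ for the profinite topology. We do not prove that they have density $1$, and we do not make $d_0(n)$ explicit.
\end{remark}

The main task is to show that $H_F$ acts irreducibly modulo every large $\ell$. Suppose that $F$ is $p$-adically close to a degeneration of hypersurfaces with monodromy $T$. Then inertia at $p$ acts through $T$ for all $\ell\ne p$ at once, and Frobenius permutes the eigenvalues of $T$. This restricts the possible dimensions of a composition factor. For each dimension $h$ we construct a degeneration that rules it out. There are three ranges.
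\begin{enumerate}
\item When $h$ is large, we use a degeneration in which almost all eigenvalues form one Galois orbit.
\item When $h$ is of intermediate size, we add one monomial to the Klein form $\sum x_i^{d-1}x_{i+1}$. The orders of the eigenvalues then divide $n+2$ integers that depend on the monomial. By theorems of Ford and of Erd\H os, Pomerance, and Schmutz, we can arrange that no Frobenius orbit has size near $h$.
\item When $h$ is small, we use a sieve to make almost all eigenvalues have orders with a large prime factor. A Jordan block disposes of the last one or two dimensions.
\end{enumerate}

\begin{remark}
Forcing irreducibility by prescribing tame inertia and Frobenius is a known technique. The closest earlier work is that of Anni and Dokchitser \cite{AD}, who treat hyperelliptic curves using Goldbach decompositions. The use of a nodal reduction to obtain a transvection is as in Hall \cite{Ha}, and Katz \cite{Ka} uses specialization near a degenerate fibre to obtain large images. Ranges (1)--(3) are analogous to the problem of invariably generating a symmetric group, whose link with divisors in intervals appears in \cite{EFG}. What is new here is a supply of degenerations of hypersurfaces that excludes every dimension.
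\end{remark}

\subsection{Applications}
Let $n$, $d$, and $\mathcal C$ be as in Theorem~\ref{thm:main}, with $\mathcal C$ the class constructed in its proof.

\begin{corollary}\label{cor:tate}
Let $F\in\mathcal C$. For every prime $\ell$, the $\ell$-adic image of $H_F$ is Zariski dense in $\GSp_N$ if $n$ is odd, and in $\Or_N$ if $n$ is even. Larsen's conjecture holds for $H^n(X_F)$. For all $k$, $i$, and $\ell$, the $G_\QQ$-invariants of $H^{2i}(X^k_{F,\ol\QQ},\QQ_\ell(i))$ are spanned by algebraic classes.
\end{corollary}

\begin{corollary}\label{cor:mt}
For a Zariski dense set of $F\in\mathcal C$, the Mumford--Tate conjecture holds for $H^n(X_F)$ at every prime. For odd $n$, the group $H_F$ is then open in the adelic points of the Mumford--Tate group, as Serre's conjecture predicts.
\end{corollary}

Corollary~\ref{cor:mt} is the only statement here that depends on the preprint \cite{BBU}.

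\begin{example}
For sextic surfaces, $N=105$. Write $\mu_k$ for the multiset of $k$th roots of unity. Formula \eqref{eq:J} below gives two degenerations, with eigenvalues $\mu_{11}+\mu_{23}+\mu_{71}$ and $\mu_{17}+\mu_{41}+\mu_{47}$. For suitable primes $p$, Frobenius groups these eigenvalues as
\[
105=1+1+1+10+22+70=1+1+1+16+40+46.
\]
Comparing subset sums shows that a surface close to both degenerations has a composition factor of dimension at least $102$ modulo every large $\ell$.
\end{example}

Section~\ref{sec:groups} contains the group theory. Section~\ref{sec:degen} relates degenerations to inertia and computes their monodromy. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the corollaries in Section~\ref{sec:app}.

\section{Definitions and Properties of Classical Groups}\label{sec:groups}

This section gives a criterion for a group to be large modulo $\ell$ (Proposition~\ref{prop:modl}) and a criterion for it to be large adelically (Proposition~\ref{prop:adelic}).

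\subsection{Notation}
Let $V$ be a lattice of rank $N\ge9$ with an alternating or symmetric form whose discriminant divides $d$. Put $A_\ell=\GSp(V\otimes\ZZ_\ell)$ in the first case and $A_\ell=\Or(V\otimes\ZZ_\ell)$ in the second. For $\ell\nmid6d$, let $G_\ell\subset A_\ell$ be $\Sp(V\otimes\ZZ_\ell)$, respectively the image of the $\ZZ_\ell$-points of the spin group. The quotient $A_\ell/G_\ell$ is abelian.

We write $A(\ell)$, $G(\ell)$, $H(\ell)$ for reductions modulo $\ell$, and put $\ol V=V\otimes\ol\FF_\ell$. Thus $G(\ell)$ is the quasisimple group $\Sp(V/\ell V)$ or $\Omega(V/\ell V)$. A \emph{pseudo-reflection} is an isometry $r$ such that $r-1$ has rank $1$. The following facts hold when $\ell$ is large in terms of $N$ and $d$.
\begin{itemize}
\item[(G1)] A subgroup of $A(\ell)$ that is generated by pseudo-reflections and irreducible on $\ol V$ either contains $G(\ell)$ or is a Weyl group of type $A_N$, $B_N$, or $D_N$. See \cite{Mc} for the alternating case and \cite{Wa,ZS} for the symmetric case.
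\item[(G2)] A closed subgroup of $G_\ell$ that surjects onto $G(\ell)$ equals $G_\ell$ \cite[Theorem 1.3]{Va}. In particular $[G_\ell,G_\ell]=G_\ell$.
\item[(G3)] The simple quotient of $G(\ell)$ is not a subquotient of $\GL_N(\ZZ_{\ell'})$ for any prime $\ell'\ne\ell$ \cite[\S\S5--6]{Se13}.
\end{itemize}

\subsection{Subgroups Modulo $\ell$}
A \emph{block system} for $H\subset A(\ell)$ is a decomposition of $\ol V$ into at least two nonzero, mutually orthogonal subspaces that are permuted by $H$.

\begin{proposition}\label{prop:modl}
Let $\ell$ be large in terms of $N$ and $d$. Suppose that $H\subset A(\ell)$ is irreducible on $\ol V$, has no block system, and contains a pseudo-reflection and an element of order $\ell$. Then $H\supset G(\ell)$.
\end{proposition}

\begin{proof}
Let $R$ be the normal subgroup generated by the pseudo-reflections in $H$. By Clifford's theorem, $\ol V$ is a direct sum of nontrivial irreducible $R$-modules $W_i$. A pseudo-reflection $x\mapsto x+c\langle x,\delta\rangle\delta$ acts nontrivially on exactly one $W_i$. That summand contains $\delta$, and the others are orthogonal to $\delta$. The vectors $\delta$ lying in $W_i$ span it. Hence the $W_i$ are mutually orthogonal and pairwise non-isomorphic, so $H$ permutes them. It follows that $R$ is irreducible.

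By (G1), either $R\supset G(\ell)$ or $|R|\le2^NN!<\ell$. In the second case an element of order $\ell$ centralizes $R$ and is therefore scalar, which is impossible.
\end{proof}

\subsection{Closed Subgroups of the Adelic Group}
The next argument follows Serre; compare \cite[Proposition 2.5]{LSTX} for the symplectic case.

\begin{proposition}\label{prop:adelic}
Let $\ell_0$ be large in terms of $N$ and $d$, and let $\Sigma$ be the set of primes up to $\ell_0$. Let $H\subset\Pi$ be closed subgroups of $\prod_\ell A_\ell$ with the same projection to $\prod_{\ell\in\Sigma}A_\ell$. If $H(\ell)\supset G(\ell)$ for all $\ell>\ell_0$, then $H\supset\prod_{\ell>\ell_0}G_\ell$ and $[H,H]=[\Pi,\Pi]$.
\end{proposition}

\begin{proof}
Fix $\ell>\ell_0$, and let $K$ be the kernel of $H\to\prod_{\ell'\ne\ell}A_{\ell'}$. By (G3), the simple quotient of $G(\ell)$ is not a subquotient of $H/K$. So it is a composition factor of the normal subgroup $K(\ell)$ of $H(\ell)$, which forces $K(\ell)\supset G(\ell)$. Now (G2) gives $[K,K]=G_\ell$. Since $H$ is closed, $[H,H]$ contains $G'=\prod_{\ell>\ell_0}G_\ell$.

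The group $\Pi/G'$ embeds in the product of $\prod_{\ell\in\Sigma}A_\ell$ with an abelian group. A commutator in it depends only on the components at $\Sigma$. Therefore $H/G'$ and $\Pi/G'$ have the same commutator subgroup.
\end{proof}

\section{Background on Degenerations of Hypersurfaces}\label{sec:degen}

\subsection{Monodromy of the Universal Family}\label{sec:univ}
Let $\Delta(F)$ be the resultant of the partial derivatives of $F$. Over $\ZZ[1/d]$, the open set $U=\{\Delta\neq0\}$ parametrizes the smooth forms. From now on, $V$ is the primitive middle cohomology lattice of a complex fibre. The groups $\Pi$ and $\Gamma$ are the images of $\pi_1(U_\QQ)$ and $\pi_1(U_{\ol\QQ})$ in $\prod A_\ell$.

The group $\Gamma$ is the closure of the topological monodromy group. The latter is generated by mutually conjugate Picard--Lefschetz transformations. For $d$ large it has finite index in the isometry group of $V$, and it equals $\Sp(V)$ when $n$ is odd and $d$ is even \cite{Be}. For odd $n$, the multiplier is the cyclotomic character. For every $F\in U(\QQ)$ we have $H_F\Gamma=\Pi$.

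\subsection{From Monodromy to Inertia}
A \emph{degeneration} is a form $F_t$ of degree $d$ with coefficients in $\ZZ[t]$ such that $\Delta(F_t)\ne0$. Its monodromy $T$ about $t=0$ is a quasi-unipotent isometry of $V$. We use the following notation.
\begin{itemize}
\item $E(T)\in\ZZ[\CC^\times]$ is the multiset of eigenvalues of $T$, and $R_T$ is the least common multiple of their orders. We put $\mu_k=\sum_{\zeta^k=1}[\zeta]$ and $1=\mu_1$.
\item $\lambda(k)$ is the exponent of $(\ZZ/k\ZZ)^\times$. If $\zeta$ has order $k$, then $\lambda(\zeta)=\lambda(k)$.
\item $s_T(h)$ is the number of eigenvalues $\zeta$ with $\lambda(\zeta)\le h$, counted with multiplicity.
\end{itemize}

A prime $p$ is \emph{admissible} for $T$ if it has order $\lambda(k)$ modulo every divisor $k$ of $R_T$. There are infinitely many such primes: take $p\equiv3\pmod 8$ to be a primitive root modulo the square of each odd prime factor of $R_T$. We say that $H\subset A(\ell)$ \emph{realizes} $T$ if it contains an isometry $\sigma$ that is conjugate in $\GL(V/\ell V)$ to $T$, and an element $\tau$ such that
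\[
\tau\sigma\tau^{-1}=\sigma^p\qquad\text{for some admissible }p.
\]

\begin{proposition}\label{prop:local}
Let $F_t$ be a degeneration with monodromy $T$, and write $\Delta(F_t)=ut^c+O(t^{c+1})$ with $u\ne0$. Let $p\nmid du$ be admissible for $T$. If $F\equiv F_p\pmod{p^{c+1}}$, then $X_F$ is smooth and $H_F(\ell)$ realizes $T$ for every prime $\ell\nmid 6dp$.
\end{proposition}

\begin{proof}
Write $F=F_p+p^{c+1}F'$ and put $F^*_t=F_t+t^{c+1}F'$. For $0\le s\le1$, we have $\Delta(F_t+st^{c+1}F')=ut^c+O(t^{c+1})$ uniformly in $s$. So $F_t^*$ also has monodromy $T$, and it defines a smooth proper family over $\ZZ_p[[t]][1/t]$.

The primitive cohomology of this family modulo $\ell$ is a lisse sheaf. It is tame along $t=0$, because the generic point of that divisor has characteristic $0$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, it is trivialized by $\mathcal O[[t^{1/m}]][1/t]$, where $p\nmid m$ and $\mathcal O/\ZZ_p$ is finite unramified and contains the $m$th roots of unity. The Galois group of this cover is generated by the loop $\sigma$ about $t=0$ and a Frobenius element $\tau$, and $\tau\sigma\tau^{-1}=\sigma^p$. The fibre of the cover at $t=p$ is a field. Hence $G_{\QQ_p}$ surjects onto this Galois group, and $F^*_p=F$.
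\end{proof}

For $\ell$ large in terms of $T$, we identify the eigenvalues of $\sigma$ with those of $T$. Their orders and multiplicities are preserved, as are the sizes of the Jordan blocks with eigenvalue $1$. On any subquotient of $\ol V$ stable under $\sigma$ and $\tau$, the multiset of eigenvalues of $\sigma$ is stable under $\zeta\mapsto\zeta^p$. The orbit of $\zeta$ has $\lambda(\zeta)$ elements. We obtain:

\begin{lemma}\label{lem:count}
Let $\ell$ be large and let $H$ realize $T$. On a composition factor of $\ol V$ of dimension $h$, every eigenvalue $\zeta$ of $\sigma$ has $\lambda(\zeta)\le h$. In particular, the composition factors of dimension at most $h$ have total dimension at most $s_T(h)$. \qed
\end{lemma}

\subsection{Computing the Eigenvalues}
Let $\eps_0,\dots,\eps_{n+1}$ be the standard basis of $\ZZ^{n+2}$, and let $|u|$ be the sum of the coordinates of $u$. Let $B$ be a set of exponent vectors of degree $d$ that spans $\QQ^{n+2}$ and contains the support of a smooth form. Given integer weights $w_b\ge0$, put
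\[
F_t=\sum_{b\in B}c_bt^{w_b}x^b .
\]
Here the $c_b$ are nonzero integers with $\Delta(F_1)\ne0$; their signs can be prescribed. Adding a constant to all weights does not affect anything below, so we may ignore the condition $w_b\geq0$.

For $I\subset\{0,\dots,n+1\}$, let $B_I=B\cap\ZZ^I$ and $L_I=\{u\in\ZZ^I:d\text{ divides }|u|\}$. When $I$ is the whole set we write $L$ for $L_I$. A \emph{cell} of $I$ is a subset $S\subset B_I$ spanning $\QQ^I$ for which there is a linear form $\omega_S$ on $\QQ^I$ with
\[
\omega_S(b)=w_b\quad(b\in S),\qquad \omega_S(b)<w_b\quad(b\in B_I\setminus S).
\]
Cells of the whole set are \emph{top cells}. We call the weights \emph{simplicial} if every cell is linearly independent. In that case, put
\[
\Vol S=[L_I:\ZZ S],\qquad [S]=\sum_{u\in L_I/\ZZ S}\bigl[e^{2\pi i\,\omega_S(u)}\bigr].
\]
If $I\neq\varnothing$, then $\Vol S=|\det S|/d$. The empty set has one cell, with $[\varnothing]=1$.

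The following is a formula of Varchenko type.

\begin{lemma}\label{lem:formula}
For simplicial weights,
\[
E(T)=\sum_I(-1)^{n-|I|}\sum_{S\text{ a cell of }I}[S].
\]
\end{lemma}

\begin{proof}
The alternating sum of the eigenvalue multisets on the cohomology of $X_{F_t}$ is $(n+1)+(-1)^nE(T)$. It is additive over the intersections $X_I$ of $X_{F_t}$ with the torus orbits in $\PP^{n+1}$, if we use compact supports. The stratum $X_{\{i\}}$ contributes $1$ if $d\eps_i\notin B$, and $0$ otherwise. If $|I|\ge2$ and $B_I$ does not span $\QQ^I$, then $X_I$ has a factor $\mathbb G_m$ and contributes $0$.

For the remaining $I$, all initial forms have linearly independent exponents, so all initial degenerations of $X_I$ are smooth. By \cite[Theorem 3.2]{St}, the contribution of $X_I$ is then a sum over the bounded faces $\gamma$ of its tropicalization. The term for $\gamma$ is $(-1)^{\dim\gamma}$ times the equivariant Euler characteristic of the initial degeneration at $\gamma$. The monodromy acts on it as translation by $\exp(2\pi i v)$, for a rational point $v$ in the relative interior of $\gamma$.

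If $\dim\gamma>0$, the initial degeneration is stable under a torus of positive dimension, and the term vanishes. The vertices correspond to the cells $S$. The initial degeneration at $S$ is a Galois cover of the hyperplane $y_1+\dots+y_{|I|}=0$ in the projective torus, and this hyperplane has Euler characteristic $(-1)^{|I|}$. The deck group is dual to $L_I/\ZZ S$, and the monodromy is the deck transformation $e^{\pm2\pi i\omega_S}$. So the term is $(-1)^{|I|}[S]$. Summing over $I$ gives the formula.
\end{proof}

Most of our sets $B$ have $n+3$ elements. Such a set satisfies a relation $\sum\gamma_bb=0$ with coprime integers $\gamma_b$, unique up to sign. Having fixed the sign, we always choose the weights so that $\sum\gamma_bw_b=1$.

\begin{lemma}\label{lem:circuit}
Let $|B|=n+3$ and $g=[L:\ZZ B]$. Then $\Vol(B\setminus\{b\})=g|\gamma_b|$ whenever $\gamma_b\ne0$. The weights are simplicial, and the top cells are the sets $S=B\setminus\{b\}$ with $\gamma_b>0$. Each element of $[S]$ has order dividing $\Vol S$ and multiplicity at most $g$. If $g=1$, then $[S]=\mu_{\Vol S}$ for every cell $S$ of every $I$.
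\end{lemma}

\begin{proof}
For $S=B\setminus\{b\}$, the group $\ZZ B/\ZZ S$ is cyclic of order $|\gamma_b|$. The linear form that agrees with $w$ on $S$ takes the value $w_b-1/\gamma_b$ at $b$. This identifies the top cells, and shows that the character $e^{2\pi i\omega_S}$ of $L/\ZZ S$ has kernel of order at most $g$.

Any cell $S'$ of $I$ is a face of the subdivision defined by $w$, and so lies in a top cell $S$. Hence $S'$ is independent, $L_I/\ZZ S'$ embeds in $L/\ZZ S$, and $\omega_S$ restricts to $\omega_{S'}$. The last assertion follows.
\end{proof}

\subsection{A Large Jordan Block}
The next lemma is a standard period computation.

\begin{lemma}\label{lem:jordan}
Let $B=\{v_0,\dots,v_{n+1},b\}$, where all coordinates of $b$ are positive and $b$ is interior to the simplex with vertices $v_i$. Take $\gamma_{v_i}>0$, $c_{v_i}>0$, and $c_b<0$. Then $T$ has a Jordan block of size at least $n+1$ with eigenvalue $1$.
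\end{lemma}

\begin{proof}
Since $x^b$ is divisible by every variable, the residue of $(t^{w_b}x^b/F_t)\,d\log x$ is a holomorphic $n$-form on $X_{F_t}$. Here $d\log x$ is the invariant volume form on the torus of $\PP^{n+1}$. On $\RR^{n+2}/\RR(1,\dots,1)$, consider the proper convex function
\[
f(u)=\sum_i c_{v_i}e^{\langle v_i-b,u\rangle},
\]
and let $\Phi(y)$ be the volume of $\{f\le e^y\}$. Then $\Phi(y)\sim Cy^{n+1}$ with $C>0$, since this region lies between two dilates of a fixed simplex by factors $y+O(1)$.

For small $t>0$, the positive real locus of $X_{F_t}$ is a sphere. In logarithmic coordinates it is a translate of $\{f=e^y\}$, where $e^y=|c_b|\,t^{-1/|\gamma_b|}$. The period of our form over it is $\pm\Phi'(y)/|c_b|$.

By regularity of the Gauss--Manin connection, this period is asymptotic to a nonzero multiple of $t^\alpha(\log t)^j$, where $T$ has a Jordan block of size greater than $j$ with eigenvalue $e^{\pm2\pi i\alpha}$. Integrating with respect to $y$ and comparing with $Cy^{n+1}$ gives $\alpha=0$ and $j=n$.
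\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Outline of the Proof}
Proposition~\ref{prop:exist} lists the degenerations we need, and Proposition~\ref{prop:large} says that a group realizing all of them is large. We deduce the theorem from these two statements in Section~\ref{sec:body}. Proposition~\ref{prop:large} is proved in Sections~\ref{sec:irr} and~\ref{sec:blocks}. The degenerations are constructed in Sections~\ref{sec:big}--\ref{sec:last}.

\subsection{Notation and Standing Assumptions}
We fix $n\ge2$ and assume that $d$ is large in terms of $n$. Asymptotic notation refers to $d\to\infty$, with constants depending on $n$. Euler's function is $\varphi$. From now on, except in the expression $e^{2\pi i\omega}$, we put
\[
e=d-1,\qquad Y=\exp\bigl((\log d)^{1/3}\bigr).
\]

\subsection{Main Body of the Proof}\label{sec:body}

\begin{proposition}\label{prop:exist}
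There are degenerations whose monodromies $T$ have the following properties.
\begin{itemize}
\item[(D1)] $T$ is a pseudo-reflection.
\item[(D2)] \emph{(One for each integer $j$ with $3\le j\le2Y$.)} $T$ has an eigenvalue of order $Q=q^{n+1}$, where $q>2Y$ is prime, $q\not\equiv1\pmod j$, and $\varphi(Q)>N-N/Y$.
\item[(D3)] \emph{(One for each integer $h$ with $Y\le h\le N/Y$.)} $T$ has a Jordan block of size at least $n+1$ with eigenvalue $1$. There is a $\nu$ such that every eigenvalue has multiplicity at most $\nu$, and fewer than $h/\nu$ distinct powers $\eta$ of eigenvalues satisfy $\lambda(\eta)\le\nu h$.
\item[(D4)] $s_T(Y)$ equals $0$ if $n$ is odd, $1$ if $n$ and $d$ are even, and $2$ if $n$ is even and $d$ is odd.
\item[(D5)] \emph{(For $n$ even.)} The generalized $1$-eigenspace of $T$ is a single Jordan block of size $n+1$. If $d$ is even, then $-1$ is not an eigenvalue. If $d$ is odd, then $-1$ is a simple eigenvalue, and every eigenvalue $\zeta\ne\pm1$ has $\lambda(\zeta)>2$.
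\item[(D6)] \emph{(For $n$ even and $d$ odd.)} $s_T(1)=0$.
\end{itemize}
\end{proposition}

Fix one such finite list of degenerations.

\begin{proposition}\label{prop:large}
For all large $\ell$, a subgroup $H\subset A(\ell)$ that realizes every $T$ in the list contains $G(\ell)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:exist} and~\ref{prop:large}]
Choose distinct large admissible primes, one for each degeneration in the list, none dividing the modulus of the given congruence class. By the Chinese Remainder Theorem, the congruences of Proposition~\ref{prop:local} cut out a subclass $\mathcal C_1$. By Proposition~\ref{prop:large}, there is an $\ell_0$ such that $H_F(\ell)\supset G(\ell)$ for all $F\in\mathcal C_1$ and all $\ell>\ell_0$. Enlarge $\ell_0$ so that it exceeds $d$ and the chosen primes, and so that Proposition~\ref{prop:adelic} applies.

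Let $\Pi_\Sigma$ be the projection of $\Pi$ to the primes $\ell\le\ell_0$. Its Frattini subgroup is open \cite[\S10.6]{Se97}; let $P$ be the finite quotient. Thin sets have density $0$ \cite[\S13.1]{Se97}, so there is an $F_1\in\mathcal C_1$ such that $H_{F_1}$ surjects onto $P$. By Chebotarev's theorem, there are primes $p_1,\dots,p_s>\ell_0$, not dividing $\Delta(F_1)$, whose Frobenius classes for $F_1$ exhaust the conjugacy classes of $P$. Put
\[
\mathcal C=\{F\in\mathcal C_1:F\equiv F_1\pmod{p_1\cdots p_s}\}.
\]
The Frobenius class at $p_i$ depends only on the point of $U(\FF_{p_i})$. So for $F\in\mathcal C$, the image of $H_F$ meets every conjugacy class of $P$, and therefore equals $P$. Thus $H_F$ surjects onto $\Pi_\Sigma$, and Proposition~\ref{prop:adelic} gives $[H_F,H_F]=[\Pi,\Pi]$.

Since $H_F\Gamma=\Pi$ and $H_F\supset[\Gamma,\Gamma]$, we have $[\Pi:H_F]\le[\Gamma:[\Gamma,\Gamma]]$. For even $n$ this is at most $2$, because $\Gamma$ is topologically generated by conjugate involutions. For odd $n$ and even $d$, the group $\Gamma=\Sp_N(\zh)$ is perfect, so $H_F=\Pi=\GSp_N(\zh)$. For any odd $n$, the group $\Pi$ is open in $\GSp_N(\zh)$, so $[\Pi,\Pi]$ is open in $\Sp_N(\zh)$ by \cite[Proposition 2.6]{LSTX}. The multiplier is surjective on $H_F$, so $H_F$ is open.
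\end{proof}

\subsection{Verifying Irreducibility}\label{sec:irr}
In this subsection and the next, $\ell$ is large and $H$ is as in Proposition~\ref{prop:large}.

\begin{lemma}\label{lem:irr}
The group $H$ is irreducible on $\ol V$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:count} repeatedly. By (D2), one composition factor has dimension at least $\lambda(Q)=\varphi(Q)$, so all the others have dimension less than $N/Y$. In (D3) we have $s_T(h)<h$, so no factor has dimension in $[Y,N/Y]$. The other factors therefore have dimension less than $Y$, and (D4) bounds their total dimension. This settles the case of odd $n$.

Let $n$ be even, and suppose that $\ol V$ is reducible. By (D4) and (D6), there are exactly two composition factors. The smaller has dimension $s=1$ if $d$ is even, and $s=2$ if $d$ is odd. Taking an orthogonal complement if necessary, we find an irreducible submodule $W$ of dimension $s$. If $W$ were isotropic, then $\ol V/W^\perp$ would supply a second small factor. Hence $\ol V=W\oplus W^\perp$.

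Now take $\sigma$ from (D5). Its generalized $1$-eigenspace is indecomposable of dimension $n+1>s$, and so lies in $W^\perp$. If $d$ is even, then $\sigma$ acts on the nondegenerate line $W$ by $-1$, which is not an eigenvalue. If $d$ is odd, then both eigenvalues of $\sigma$ on $W$ have $\lambda\le2$. So both equal $-1$, but $-1$ is a simple eigenvalue. Either way we have a contradiction.
\end{proof}

\subsection{Excluding Block Systems}\label{sec:blocks}

\begin{lemma}\label{lem:blocks}
The group $H$ has no block system.
\end{lemma}

\begin{proof}
Suppose that there is one. By Lemma~\ref{lem:irr}, it consists of $j\ge2$ blocks of the same dimension $h=N/j$. For a pair $(\sigma,\tau)$ realizing some $T$, call an orbit of $\langle\sigma\rangle$ on the blocks a \emph{cycle}. The element $\tau$ permutes the cycles. Consider a cycle of length $c$ containing a block $W$. The characteristic polynomial of $\sigma$ on the span of the cycle is $P(x^c)$, where $P$ is the characteristic polynomial of $\sigma^c$ on $W$.

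\emph{Case 1: $h\le2$.} Take $\sigma$ from (D3). The unipotent element $\sigma^{R_T}$ has order $\ell>j$, so it fixes every block. But it has a Jordan block of size at least $n+1\ge3$.

\emph{Case 2: $Y\le h\le N/Y$.} Use (D3) for this $h$. The number of cycles whose span has the eigenvalue $1$ is between $1$ and $\nu$, and $\tau$ permutes these cycles. So one of them is stable under $\tau^f$ for some $1\le f\le\nu$. Let $c$ be its length and $W$ one of its blocks.

The $h$ eigenvalues $\eta$ of $\sigma^c$ on $W$ are powers of eigenvalues of $\sigma$, and each has multiplicity at most $\nu$. They form a multiset stable under $\eta\mapsto\eta^{p^f}$. The orbit of $\eta$ has at least $\lambda(\eta)/f$ elements, so $\lambda(\eta)\le\nu h$. By (D3) there are fewer than $h/\nu$ such $\eta$. This accounts for fewer than $h$ eigenvalues, a contradiction.

\emph{Case 3: $3\le h<Y$ or $j<Y$.} Use (D2) with modulus $h$ in the first situation and with modulus $2j$ in the second. Since $T$ is integral and $2\varphi(Q)>N$, each primitive $Q$th root of unity is a simple eigenvalue.

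Consider a cycle whose span has one of these eigenvalues, and let $c$ be its length. The eigenvalues on the span are stable under multiplication by $\mu_c$. If $c$ had a prime factor $q'\ne q$, then $T$ would also have at least $\varphi(Q)$ eigenvalues of order $q'Q$, which is too many. If $Q$ divided $c$, then $N\ge ch\ge3Q$, which is false. So $c$ divides $q^n$.

The eigenvalues of order $Q$ on the span are therefore exactly the $c$th roots of the eigenvalues of order $Q/c$ of $\sigma^c$ on a block $W$. Let $h_1$ be the number of the latter. It is even, because $\sigma^c$ is an isometry of the nondegenerate space $W$ and $Q/c\geq3$.

The element $\tau$ permutes the eigenlines of order $Q$ transitively, and hence also the cycles under consideration. If these cycles contain $j_1$ blocks in all, then $\varphi(Q)=j_1h_1$, and so
\[
jh-j_1h_1<N/Y .
\]
If $h<Y$, then $j>N/Y$, which forces $h_1=h$. If $j<Y$, then $h>N/Y$, which forces $j_1=j$. So $h$, respectively $2j$, divides $\varphi(Q)=q^n(q-1)$. As $q>2Y$, it divides $q-1$. This contradicts (D2).
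\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
The group $H$ contains a pseudo-reflection by (D1) and an element of order $\ell$ by (D3). Apply Proposition~\ref{prop:modl}, using Lemmas~\ref{lem:irr} and~\ref{lem:blocks}.
\end{proof}

It remains to prove Proposition~\ref{prop:exist}. For (D1), take a pencil through a rational hypersurface with a single ordinary double point, transverse to the discriminant. For (D6), take $tx_0^d+x_1^d+\dots+x_{n+1}^d$. Its monodromy generates the deck group of a cyclic cover of $\PP^n$ of degree $d$, so its eigenvalues on primitive cohomology are nontrivial $d$th roots of unity. For odd $d$ these have $\lambda\ge2$.

\subsection{Constructing (D2)}\label{sec:big}
By the Prime Number Theorem with the classical error term, the interval $[d-d/Y^2,d-1]$ contains $(1+o(1))d/(Y^2\log d)$ primes. For $3\le j\le2Y$, at most a proportion $1/2+o(1)$ of them are $1$ modulo $j$. This follows from the Brun--Titchmarsh inequality when $\varphi(j)\ge4$, and from the Prime Number Theorem in progressions when $j\in\{3,4,6\}$. Choose a prime $q\not\equiv1\pmod j$ in this interval. Since $N\sim d^{n+1}$ and $N\le d^{n+1}$, we have
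\[
N-\varphi(Q)\le d^{n+1}-(q-1)^{n+1}=O(N/Y^2),
\]
which is less than $N/Y$.

Let $B$ consist of all exponents of degree $d$. Let $S$ consist of the exponents of
\[
1,\quad x_1^qx_2,\quad x_2^qx_3,\quad\dots,\quad x_n^qx_{n+1},\quad x_{n+1}^q,
\]
homogenized to degree $d$ using $x_0$. The group $L/\ZZ S$ is cyclic of order $Q$. Choose a rational linear form $\omega$, integral on $S$, such that $e^{2\pi i\omega}$ is a faithful character of this group. Put $w_b=\omega(b)$ on $S$, and choose integers $w_b>\omega(b)$ off $S$.

Every linear relation among elements of $B$ involves an element outside $S$. So we can choose these integers to avoid the finitely many hyperplanes on which the weights are not simplicial. Then $S$ is a top cell with $[S]=\mu_Q$. Cells of proper subsets $I$ have volume at most $d^n<Q$, so they contain no root of unity of order $Q$. By Lemma~\ref{lem:formula}, $T$ has an eigenvalue of order $Q$.

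\subsection{Constructing (D3)}\label{sec:mid}
We first record some identities for a loop of $k\geq3$ variables. Take indices modulo $k$ and put $v_i=e\eps_i+\eps_{i+1}$. The form $\sum x^{v_i}$ is smooth, and $\det(v_i)=e^k-(-1)^k$. For $b\in\ZZ^k$, set
\[
\alpha_i(b)=\sum_{j=0}^{k-1}(-1)^je^{k-1-j}b_{i-j}.
\]
Then
\begin{equation}\label{eq:loop}
\sum_i\alpha_i(b)v_i=\bigl(e^k-(-1)^k\bigr)b,\qquad \alpha_i(b)\equiv(-1)^{k-1}|b|\pmod d .
\end{equation}
If $1\le b_i<e$ for all $i$, then pairing consecutive terms shows that every $\alpha_i(b)$ is positive.

Now let $k=n+2$ and $m=(e^k-(-1)^k)/d$, so that $m\sim d^{n+1}$. For an exponent $b$ of degree $d$ with positive coordinates, put $a_i=\alpha_i(b)/d$. These are positive integers with
\[
\sum a_i=m,\qquad \sum a_iv_i=mb,\qquad a_{i-1}\equiv-ea_i\pmod m.
\]
Any one $a_i$ thus determines all the others, and hence determines $b$. So each map $b\mapsto a_i$ is an injection into $[1,m]$. Its domain has $\binom{d-1}{n+1}\gg m$ elements. This lets us choose $b$ so that all the $a_i$ behave like typical integers.

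\begin{lemma}\label{lem:typical}
Let $Z=\exp((\log\log d)^2)$. Uniformly for $Y\le h\le N/Y$, all but $o(m)$ integers $a\in[1,m]$ have the following properties:
\begin{enumerate}
\item $\gcd(a,m)\le Z$, and $a$ has at most $Z$ divisors;
\item $k\le Z\lambda(k)$ for every divisor $k$ of $a$;
\item $a$ has no divisor in $(h/Z^3,hZ^3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean of $\log\gcd(a,m)$ is at most $\sum_{q\mid m}(\log q)/(q-1)\ll\log\log m$, where $q$ runs over primes. The mean number of divisors is $O(\log m)$. This gives (1).

By \cite[Theorem 2]{EPS}, we have $\lambda(a)=a/(\log a)^{\log\log\log a+O(1)}$ on a set of density $1$. So $a/\lambda(a)\le Z$ for all but $o(m)$ of our integers. For $k\mid a$, we have $k/\varphi(k)\le a/\varphi(a)$. We also have $\varphi(k)/\lambda(k)\le\varphi(a)/\lambda(a)$, because $(\ZZ/k\ZZ)^\times$ is a quotient of $(\ZZ/a\ZZ)^\times$. This gives (2).

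By \cite[Theorem 1(v), (vi)]{Fo}, the number of integers up to $x$ with a divisor in $(y,z]$ is $o(x)$, provided that $z\ge2y$ and $\log(z/y)=o(\log\min(y,x/z))$. This applies with $x=m$ because $\log Z=o(\log Y)$, and it gives (3).
\end{proof}

Choose $b$ so that every $a_i$ has these three properties, and let $B=\{v_0,\dots,v_{n+1},b\}$, with signs as in Lemma~\ref{lem:jordan}. That lemma provides the Jordan block. By Lemma~\ref{lem:circuit}, the top cells are $S_i=B\setminus\{v_i\}$, of volume $a_i$, and $g$ divides $\gcd(a_0,m)\le Z$. A proper nonempty $I$ has $|B_I|<|I|$, so it has no cells. Hence
\[
E(T)=\sum_i[S_i]+(-1)^n .
\]
Every multiplicity is at most $\nu=(n+3)Z$. The order $k$ of any power of an eigenvalue divides some $a_i$. If $\lambda(k)\le\nu h$, then $k\le hZ^3$ by (2), and so $k\le h/Z^3$ by (3). By (1), the number of roots of unity of such orders is at most $(n+2)Z\cdot h/Z^3$. This is less than $h/\nu$, as (D3) requires.

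\subsection{Constructing (D4)}\label{sec:small}

\begin{lemma}\label{lem:sieve}
Let $f\in\ZZ[x]$ be quadratic with no fixed prime divisor, and let $1\le P\le d^{n+2}$. There is an integer $k\in[1,d/2]$ such that $f(k)$ is coprime to $P$ and has no prime factor up to $Y+1$.
\end{lemma}

\begin{proof}
The polynomial $f$ has at most $\min(2,q-1)$ roots modulo each prime $q$, and $Y=d^{o(1)}$. By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, there are $\gg d/(\log Y)^2$ values of $k$ for which $f(k)$ has no prime factor up to $Y+1$, uniformly in $f$. The larger prime factors of $P$ remove only $O(d\log d/Y)$ of these.
\end{proof}

\subsubsection{The case where $n$ or $d$ is odd}
Put $c=\sum_{i=0}^n(-1)^ie^{n-i}=(e^{n+1}+(-1)^n)/d$ and $f(x)=x(e^{n+1}-cx)$. Since $c$ is coprime to $e$, no odd prime divides all values of $f$. Moreover $f(1)$ is odd. Indeed, if $e$ is even then $c$ is odd, and if $e$ and $n$ are odd then $c$ is even. Choose $k$ by Lemma~\ref{lem:sieve} with $P=e$, and put $a=e^{n+1}-ck>0$.

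Let $B$ consist of $v_i=e\eps_i+\eps_{i+1}$ for $0\le i\le n$, together with $d\eps_{n+1}$ and $u=k\eps_0+(d-k)\eps_{n+1}$. The set $B\setminus\{u\}$ is the support of a smooth form and has volume $e^{n+1}$. The relation is
\[
a\cdot d\eps_{n+1}+\sum_{i=0}^n(-1)^ike^{n-i}v_i-e^{n+1}u=0,
\]
and its coefficients are coprime. So $g=1$ in Lemma~\ref{lem:circuit}. The top cells have volumes $a$ and $ke^{n-i}$ for even $i$.

The elements $v_i$ and $u$ are the edges of a cycle on the vertices $0,\dots,n+1$. A proper nonempty $I$ therefore has $|B_I|\ge|I|$ only when it is an arc containing $n+1$. Such an arc is the complement of $\{i,\dots,j-1\}$, with $0\le i<j\le n+1$. Its unique cell is $B_I$, whose matrix is triangular. The volume is $e^{n+1-j}$ if $i=0$ and $ke^{n+1-j}$ if $i>0$, and the sign in Lemma~\ref{lem:formula} is $(-1)^{j-i}$. For fixed $j$, the signs with $i>0$ sum to $-1$ if $j$ is even and to $0$ if $j$ is odd. Altogether,
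\[
E(T)=\mu_a+(-1)^n+\sum_{i=0}^n(-1)^i\bigl(\mu_{ke^{n-i}}-\mu_{e^{n-i}}\bigr).
\]
The eigenvalue $1$ has multiplicity $1+(-1)^n$. Every other eigenvalue has order divisible by a prime factor of $ak$, and so has $\lambda>Y$. Thus $s_T(Y)=1+(-1)^n$.

\subsubsection{The case where $n$ and $d$ are even}
Apply Lemma~\ref{lem:sieve} repeatedly to $f(x)=x(d-x)$. We obtain $k_0,\dots,k_{n/2}$ such that the integers $k_j(d-k_j)$ are pairwise coprime and have no prime factor up to $Y+1$. Let $B$ consist of the $d\eps_i$, with weight $1$, and the $k_j\eps_{2j}+(d-k_j)\eps_{2j+1}$, with weight $0$.

The cells are the unions of cells of subsets of the pairs $\{2j,2j+1\}$, so the weights are simplicial. To a cell $S$ of $I$, attach the element
\[
\langle S\rangle=\sum_{u\in\ZZ^I/\ZZ S}\bigl[e^{2\pi i\,\omega_S(u)},\ |u|\bmod d\bigr]\in\ZZ[\CC^\times\times\ZZ/d\ZZ].
\]
This is multiplicative over the pairs, and $[S]$ is its part of degree $0\in\ZZ/d\ZZ$.

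Fix a pair, with basis $\eps,\eps'$, and write $k=k_j$. Each of the two singletons gives $\theta=\sum_{v\bmod d}[e^{2\pi iv/d},v]$. The pair itself has two cells. For $S=\{d\eps,\ k\eps+(d-k)\eps'\}$, the group $\ZZ^2/\ZZ S$ is the product of cyclic groups of orders $d$ and $d-k$, generated by $\eps$ and $\eps'-\eps$. The form $\omega_S$ takes the values $1/d$ and $-1/(d-k)$ on these generators. So $\langle S\rangle=\theta\mu_{d-k}$, with $\mu_{d-k}$ in degree $0$. By symmetry, the other cell gives $\theta\mu_k$.

It follows that $E(T)$ is the degree-$0$ part of $\prod_j\bigl(1+\theta(\mu_{k_j}+\mu_{d-k_j}-2)\bigr)$. For $s\ge1$, the degree-$0$ part of $\theta^s$ is $d^{s-1}$. Hence
\[
E(T)=1+\sum_{\varnothing\ne J\subset\{0,\dots,n/2\}}d^{|J|-1}\prod_{j\in J}(\mu_{k_j}+\mu_{d-k_j}-2).
\]
Every eigenvalue in the sum over $J$ is a product of nontrivial roots of unity of coprime orders. Its order has a prime factor greater than $Y+1$. Thus $s_T(Y)=1$.

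\subsection{Constructing (D5)}\label{sec:last}
Let $n$ be even. We use the loop $v_0,\dots,v_n$ of Section~\ref{sec:mid} on the first $k=n+1$ variables. Put $r=(e^{n+1}+1)/d$, which is odd. Take positive integers $b_0,\dots,b_n$ with sum $e$, and put
\[
a_i=\alpha_i(b_0,\dots,b_n),\qquad b=(b_0,\dots,b_n,1),\qquad B=\{v_0,\dots,v_n,d\eps_{n+1},b\},
\]
with signs as in Lemma~\ref{lem:jordan}. By \eqref{eq:loop}, we have $rd\cdot b=\sum a_iv_i+r\cdot d\eps_{n+1}$. The top cells have volumes $a_0,\dots,a_n,r$.

Suppose that $\gcd(a_0,r)=1$, so that $g=1$. The other cells are the loop, of volume $r$, the singleton $\{d\eps_{n+1}\}$, and $\varnothing$. They contribute $-\mu_r-1+1$. Therefore
\begin{equation}\label{eq:J}
E(T)=\mu_{a_0}+\dots+\mu_{a_n}.
\end{equation}
The eigenvalue $1$ has multiplicity $n+1$, so by Lemma~\ref{lem:jordan} it forms a single Jordan block. (For $n=2$ and $d=6$, the choices $(1,1,3)$ and $(1,2,2)$ give the example in the introduction.)

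If $d$ is even, then $a_i\equiv e\equiv1\pmod2$ for all $i$, so $-1$ is not an eigenvalue.

If $d$ is odd, we need exactly one $a_i$ to be even and none to be divisible by $3$ or $4$. This suffices, because $\lambda(k)\le2$ only when $k\mid24$. We arrange it by choosing the $b_i$ modulo $12$, with sum $e$.
\begin{itemize}
\item Modulo $4$, we have $a_i\equiv b_{i+1}-eb_{i+2}$. Take $b_0\equiv e+2$, and take $b_1,\dots,b_n$ odd with sum $2$ modulo $4$. Then $a_n\equiv2$, and the other $a_i$ are odd.
\item If $3\mid d$, then $a_i\equiv e\not\equiv0\pmod3$ automatically. If $3\nmid d$, then $3\nmid e^{n+1}+1$. By \eqref{eq:loop}, the map $(b_i)\mapsto(a_i)$ is then bijective modulo $3$, and $\sum a_i=r\sum b_i$. So it is enough to choose nonzero residues $a_i$ with sum $re$.
\end{itemize}
For even $d$, fix any residues modulo $12$ with sum $e$.

It remains to achieve $\gcd(a_0,r)=1$. Fix $b_2,\dots,b_n\in[1,12]$ in the chosen classes. Let $b_0=z$ run through its class in $[1,e-12n]$, and let $b_1$ be determined by the sum. Then $a_0=(e^n-1)z+\text{const}$.

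Let $q$ be a prime factor of $r$. If $q\mid d$, then $a_0\equiv e\not\equiv0\pmod q$. Otherwise $q>3$ and $e(e^n-1)\equiv-d\not\equiv0\pmod q$, so exactly one class of $z$ modulo $q$ is excluded. By inclusion--exclusion, the number of permissible $z$ is at least
\[
\Bigl(\frac e{12}-n-1\Bigr)\frac{\varphi(r)}r-\#\{\text{divisors of }r\}.
\]
This is positive, since $r/\varphi(r)$ and the number of divisors of $r$ are both $d^{o(1)}$. This completes the proof of Proposition~\ref{prop:exist}, and hence of Theorem~\ref{thm:main}. \qed

\section{Applications of Theorem~\ref{thm:main}}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:tate}]
For $\ell\le\ell_0$, the $\ell$-adic images of $H_F$ and $\Pi$ agree, and the latter is Zariski dense by the results recalled in Section~\ref{sec:univ}. For $\ell>\ell_0$, the image contains $G_\ell$ by Proposition~\ref{prop:adelic}. It also has surjective multiplier when $n$ is odd, and an element of determinant $-1$ when $n$ is even, by (D1). This proves Zariski density. The inclusion of $G_\ell$ for all large $\ell$ is the assertion of Larsen's conjecture in this case.

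The cohomology of $X_F$ is the direct sum of its primitive part and the powers of the hyperplane class, and the projectors are algebraic over $\QQ$. By the K\"unneth formula, it is enough to consider invariants in twists of tensor powers of the primitive part. By the first fundamental theorem of invariant theory for $\Sp_N$ and $\Or_N$, these are spanned by products of the tensor dual to the intersection form. That tensor is the primitive component of the diagonal, and so is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mt}]
Write $\mathcal C=F_0+M\Lambda$. For $(F,F')$ in a Zariski dense subset of $\mathcal C\times\Lambda$, the pencil $F+tMF'$ is a Lefschetz pencil. Its members with $t\in\ZZ$ lie in $\mathcal C$.

By \cite[Theorem 1.2]{BBU}, in a Lefschetz pencil over $\QQ$ and for a fixed prime $\ell$, the $\ell$-adic Mumford--Tate conjecture holds in degree $n$ for a set of $t\in\mathbb N$ of density $1$. Apply this with $\ell=2$. For such $t$, Corollary~\ref{cor:tate} shows that the Mumford--Tate group of the twisted primitive cohomology is $\GSp_N$ or $\SO_N$. By the same corollary, this is the identity component of the $\ell$-adic monodromy group for every $\ell$. The final assertion is Theorem~\ref{thm:main}(1).
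\end{proof}

\end{document}
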